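\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Restriction inequalities and Weyl sums]{Restriction inequalities for hyperbolic hypersurfaces and square-root cancellation in Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Stein's restriction conjecture for smooth hypersurfaces of nonvanishing Gaussian curvature, scaling line included, implies square-root cancellation in Weyl sums: for each $k\ge3$ and almost every $\theta$, the sum $\sum_{a\le N}e^{2\pi i(ax+a^k\theta)}$ is $O(N^{1/2+\eps})$ uniformly in $x$. The same conclusion follows from the weakest, $L^\infty\to L^q$, form of the conjecture for hypersurfaces of any fixed finite smoothness. One ruled perturbation of the hyperbolic paraboloid in each odd dimension suffices. We also show that the corresponding local smoothing estimates are false, already in three dimensions.
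\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the Fourier restriction problem for the ruled hypersurfaces
$$
\Sigma_\phi:=\{(\xi\cdot\eta+\phi(\xi),\xi,\eta):\xi,\eta\in Q\}\subset\R^n,\qquad Q:=[-1,1]^m,\quad n=2m+1.
$$
With $e(z):=e^{2\pi iz}$, the associated extension operator is
$$
\E_\phi f(t,x,y):=\iint e\big(t(\xi\cdot\eta+\phi(\xi))+x\cdot\xi+y\cdot\eta\big)f(\xi,\eta)\,d\xi\,d\eta,
$$
and we write $\RR^*_\phi(p\to q)$ for the assertion that it maps $L^p(Q\times Q)$ boundedly into $L^q(\R^n)$. The Hessian determinant of $\xi\cdot\eta+\phi(\xi)$ equals $\pm1$ whatever $\phi$ may be. For smooth $\phi$, Stein's restriction conjecture \cite{Stein79} therefore predicts $\RR^*_\phi(p\to q)$ whenever
$$
q>\tfrac{2n}{n-1}\qquad\text{and}\qquad q\ge\tfrac{n+1}{n-1}\,p'.
$$
Equality in the second condition defines the \emph{scaling line}.

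Much of the conjecture has recently been settled. OpenAI's local smoothing theorem \cite{OAIwave} gives the conjectured range of $q$ for spheres in all dimensions. For negatively curved surfaces in $\R^3$, work beginning with Lee \cite{Lee} and Vargas \cite{Vargas} has reached $q>\frac{22}7$ away from the scaling line \cite{DW,GLX}, and Temur \cite{Temur} has deduced the whole conjecture for the hyperbolic paraboloid from results of OpenAI and Demeter--Wu. The surfaces $\Sigma_\phi$ with $m=1$ were studied by Buschenhenke, M\"uller and Vargas \cite{BMV}. On the scaling line, however, estimates for hyperbolic surfaces beyond the Stein--Tomas range have required extra structure. Stovall \cite{Stovall} treated the hyperbolic paraboloid; Bruce, Oliveira e Silva and Stovall \cite{BOS} the hyperbolic hyperboloid; and Craig and Stovall \cite{CS} surfaces that are polynomial or obey a finite type condition. No such hypothesis is needed to reach the scaling line for elliptic surfaces \cite{TVV}, and one might expect its removal to be a technical matter. We show that, in high dimensions, the conjecture without such a hypothesis contains an open problem of analytic number theory.

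To describe that problem, let $k\ge3$ be an integer, and for $c\in\C^N$ set
$$
\M c(\theta):=\sup_{x\in\R}\Big|\sum_{a=1}^Nc_a\,e(ax+a^k\theta)\Big|,\qquad W_k(N):=\sup_{\|c\|_2=1}\|\M c\|_{L^2([0,1])}.
$$
Then $1\le W_k(N)\le N^{1/2}$, and square-root cancellation is the statement $W_k(N)\lesssim_\eps N^\eps$. Bounds for Weyl sums that hold for almost all values of some coefficients, uniformly in the others, have been pursued by Flaminio and Forni \cite{FF}, Wooley \cite{Wooley}, and Chen and Shparlinski \cite{ChS}. They also govern the regularity of periodic dispersive waves \cite{ES}. As far as we know, square-root cancellation in $\M c$ is open for every $k\ge3$, even when $c_a\equiv1$.

The standard route is through mean values. An $\ell^2\to L^s(\T^2)$ estimate with loss $N^\eps$ gives $W_k(N)\lesssim_\eps N^{1/s+\eps}$, by Bernstein's inequality. For $k=3$, Bourgain \cite{Bourgain93} proved such an estimate with $s=6$ and conjectured it with $s=8$. It is false for $s>2k+2$, so this route cannot go below the exponent $\frac1{2k+2}$.

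Our main result is the following.

\begin{theorem}\label{T:main}
For each $k\ge3$ there is a constant $C_k$ such that the following statements hold in every odd dimension $n=2m+1\ge3$.
\begin{itemize}
\item[(a)] There exists $\phi\in C^\infty(\R^m)$ such that, if $\RR^*_\phi(p\to q)$ holds for all $q=\frac{n+1}{n-1}p'>\frac{2n}{n-1}$, then
\begin{equation}\label{E:main}
W_k(N)\lesssim_\eps N^{\frac{C_k}n+\eps}\qquad\text{for every }\eps>0.
\end{equation}
\item[(b)] For every integer $r\ge2$, there exists $\phi\in C^r(\R^m)$ such that, if $\RR^*_\phi(\infty\to q)$ holds for all $q>\frac{2n}{n-1}$, then \eqref{E:main} holds.
\end{itemize}
When $k=3$ and $n\equiv1\pmod{16}$, the constant $C_k$ may be replaced by $\frac{13}2$.
\end{theorem}

For cubic sums, the restriction conjecture for a single smooth hypersurface in $\R^{49}$ would thus improve the exponent $\frac16$. In $\R^{65}$ it would give $\frac1{10}$, which is better than the exponent $\frac18$ supplied by Bourgain's conjecture. Letting the dimension grow, we obtain the optimal bounds.

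\begin{corollary}\label{C:weyl}
Suppose that, in infinitely many odd dimensions, either Stein's conjecture holds for all compact smooth hypersurfaces (with boundary) of nonvanishing Gaussian curvature, or its $L^\infty\to L^q$ form holds for all such hypersurfaces of class $C^r$, for some finite $r\ge2$. Let $k\ge3$, let $\eps>0$, and let $(c_a)_{a\ge1}$ be a bounded sequence.
\begin{itemize}
\item[(1)] We have $W_k(N)\lesssim_\eps N^\eps$, and for almost every $\theta$,
$$
\sup_x\Big|\sum_{a\le N}c_a\,e(ax+a^k\theta)\Big|=O(N^{\frac12+\eps}).
$$
\item[(2)] If $1\le j\le k/3$, then for almost every $(\theta_{j+1},\dots,\theta_k)$,
$$
\sup_{\theta_1,\dots,\theta_j}\Big|\sum_{a\le N}c_a\,e(\theta_1a+\dots+\theta_ka^k)\Big|=O(N^{\frac12+\eps}).
$$
\item[(3)] If $0<s'<s\le1$, the solution of the Airy equation $u_t+u_{xxx}=0$ with datum in $H^s(\T)$ belongs to $C^{s'}(\T)$ at almost every time.
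\end{itemize}
\end{corollary}

We neither prove nor disprove the restriction conjecture for these hypersurfaces. Read in the other direction, Theorem~\ref{T:main} says that a lower bound $W_k(N)\ge N^\delta$ along a sequence $N\to\infty$, for any one $k\ge3$ and any $\delta>0$, would refute it in all large odd dimensions.

For local smoothing, through which the conjecture for spheres was proved, we can settle the corresponding question. Let $n=3$ and consider the inequality
\begin{equation}\label{E:LS}
\|\E_\phi f\|_{L^q([0,R]\times\R^2)}\lesssim R^{1-\frac2p+\kappa}\|\E_\phi f(0,\cdot)\|_{L^p(\R^2)},\qquad q=2p',
\end{equation}
for $R\ge1$ and $f$ supported in $Q\times Q$. For the elliptic paraboloid, inequalities of this type are equivalent to extension inequalities \cite{LRS}. The case $p=q=3$, with $\kappa>0$ arbitrary, is the critical local smoothing estimate, proved for that surface in \cite{OAIdiag}.

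\begin{proposition}\label{P:neg}
There exists $\phi\in C^\infty(\R)$ for which \eqref{E:LS} with $\kappa=0$ fails for every $2<p<\infty$. For every integer $r\ge2$, there exists $\phi\in C^r(\R)$ for which \eqref{E:LS} fails whenever $2<p<\infty$ and $0\le\kappa<\frac1r(\frac12-\frac1p)$.
\end{proposition}

\subsection*{Overview}
Section~\ref{S:neg} contains the proof of Proposition~\ref{P:neg}. It rests on the fact that contracting the rulings costs nothing on the scaling line, so that one smooth function can conceal any sequence of smooth functions near a flat point. (Oscillation near a flat point was used for counterexamples by Sj\"olin \cite{Sjolin}.) Thus $\phi$ is essentially arbitrary, and we may use it to linearize a maximal operator. In Section~\ref{S:L1} we reduce the estimation of $W_k$ to an $L^1$ inequality.

The core of the argument occupies Sections~\ref{S:pencil} and~\ref{S:focus}. A quadratic phase in $\eta$ turns $\E_\phi$ into an evolution in $x$ alone, whose phase is quadratic in time. We construct a matrix pencil whose determinant has almost all of its roots at a prescribed time $s$, although the pencil depends on $s$ only through $s$ and $s^k$. For each integer $a\le N$ this gives a wave that focuses at time $a$ almost as strongly as possible. We then choose $\phi$ so that the correlations of a single wave with these $N$ focusing waves compute $\M c$. Pencils with degenerate determinant go back to the examples of Bourgain \cite{Bourgain91} and Wisewell \cite{Wisewell} for variable coefficient operators, and the rulings of the hyperbolic paraboloid were used by Mockenhaupt and Tao \cite{MT} to embed the Kakeya problem in the restriction problem. Theorem~\ref{T:main} is deduced in Section~\ref{S:proof}, and Corollary~\ref{C:weyl} in Section~\ref{S:cor}.

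\subsection*{Notation}
Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $k$, $m$, $r$, the Lebesgue exponents, and any operator norm assumed finite, but never on $N$ or on the index $j$ of the rescalings below. For a symmetric matrix $S$ we write $S[\xi]:=\xi\cdot S\xi$. The inverse Fourier transform is $\check g(x):=\int g(\xi)e(x\cdot\xi)\,d\xi$. We fix $\chi\in C_c^\infty((-2,2)^m)$ with $0\le\chi\le1$ and $\chi=1$ on $Q$.

\section{The negative result: Proof of Proposition~\ref{P:neg}}\label{S:neg}

We describe the rescaling in every dimension, since it will be needed again. For $j\ge2$, set $\xi_j:=(1/j,0,\dots,0)$ and $\rho_j:=(10j)^{-2}$. The cubes $\xi_j+2\rho_jQ$ are pairwise disjoint subsets of $Q$. Given real functions $\psi_j\in C_c^\infty((-2,2)^m)$ and numbers $0<\delta_j\le1$, defined for all large $j$, put
\begin{equation}\label{E:glue}
\phi(\xi):=\sum_j\delta_j\,\psi_j\Big(\frac{\xi-\xi_j}{\rho_j}\Big).
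\end{equation}
Then $\phi\in C^r$ provided that
\begin{equation}\label{E:Cr}
\sum_j\delta_j\rho_j^{-r}\|\psi_j\|_{C^r}<\infty,
\end{equation}
and $\phi\in C^\infty$ if the $\delta_j$ decrease rapidly enough.

For $f$ supported in $Q\times\R^m$, define
$$
T_jf(\xi,\eta):=f\Big(\frac{\xi-\xi_j}{\rho_j},\frac{\rho_j\eta}{\delta_j}\Big).
$$
A change of variables gives
\begin{equation}\label{E:rescale}
|\E_\phi T_jf(t,x,y)|=\delta_j^m\,\big|\E_{\psi_j}f\big(\delta_jt,\ \rho_jx,\ \delta_j\rho_j^{-1}(y+t\xi_j)\big)\big|,
\end{equation}
and consequently
\begin{equation}\label{E:norms}
\|\E_\phi T_jf\|_q=\delta_j^{m-\frac{m+1}q}\|\E_{\psi_j}f\|_q,\qquad\|T_jf\|_p=\delta_j^{\frac mp}\|f\|_p.
\end{equation}
The two powers of $\delta_j$ agree precisely on the scaling line.

\begin{proof}[Proof of Proposition~\ref{P:neg}]
Let $m=1$, and take
$$
\psi_j(\xi):=\chi(\xi)\cos(2\pi2^j\xi^2),\qquad f_j(\xi,\eta):=e(-2^j\xi^2)f(\xi,\eta),\qquad f(\xi,\eta):=\chi(2\xi)\chi(2\eta).
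$$
Van der Corput's lemma and Plancherel's theorem give $\|\check f_j\|_\infty\lesssim2^{-j/2}$ and $\|\check f_j\|_2\lesssim1$. Hence $\|\check f_j\|_p\lesssim2^{-j(1/2-1/p)}$.

For each $t$, the Fourier series $e(t\cos2\pi u)=\sum_{l\in\Z}\gamma_l(t)e(lu)$ converges absolutely, and $\gamma_1(t)=\pi it+O(t^2)$ as $t\to0$. Insert this series, with $u=2^j\xi^2$, in the integral defining $\E_{\psi_j}f_j$. Each term with $l\ne1$ tends to zero as $j\to\infty$, so $\E_{\psi_j}f_j\to\gamma_1(t)\E_0f$ pointwise. The limit is continuous and nonzero at $(t,0,0)$ for small $t>0$. By Fatou's lemma,
$$
\|\E_{\psi_j}f_j\|_{L^q([0,1]\times\R^2)}\gtrsim1
$$
for all large $j$.

Now apply \eqref{E:LS} to $T_jf_j$ with $R=\delta_j^{-1}$, assuming $\delta_j\le\rho_j$ so that $T_jf_j$ is supported in $Q\times Q$. By \eqref{E:rescale}, the left side is $\gtrsim\delta_j^{1-2/q}=\delta_j^{1/p}$, while the right side equals $\delta_j^{1/p-\kappa}\|\check f_j\|_p$. Thus
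$$
1\lesssim\delta_j^{-\kappa}\,2^{-j(\frac12-\frac1p)}.
$$
For $\kappa=0$ this is impossible however small the $\delta_j$ are, which proves the first assertion. For the second, take $\delta_j:=j^{-2}(2^{-j}\rho_j)^r$. Then \eqref{E:Cr} holds, and the last display forces $r\kappa\ge\frac12-\frac1p$.
\end{proof}

\section{Reduction to an $L^1$ inequality}\label{S:L1}

Define
$$
A_k(N):=\max_{\|c\|_2=1}\int_0^1\M c(\theta)\,d\theta.
$$
By Parseval's identity in $x$, we have $\M c\ge\|c\|_2$ everywhere, so $A_k(N)\ge1$. The following lemma is an instance of Stein's method of random translations \cite{Stein61}.

\begin{lemma}\label{L:L1}
For $N\ge2$, we have $W_k(N)\lesssim(\log N)^{1/2}A_k(N)$.
\end{lemma}

\begin{proof}
Let $\|c\|_2=1$ and $\lambda>0$, and suppose that $\Theta:=\{\theta\in\T:\M c(\theta)>\lambda\}$ has positive measure. Put $J:=\lceil1/|\Theta|\rceil\le2/|\Theta|$. Choose uniform random points $\theta_1,\dots,\theta_J\in\T$ and random signs $\epsilon_1,\dots,\epsilon_J$, all independent, and set
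$$
c_a':=c_a\sum_{i=1}^J\epsilon_i\,e(a^k\theta_i).
$$
Then $\mathbb E\|c'\|_2^2=J$. Averaging over all the signs except one and using convexity, we see that
$$
\mathbb E_\epsilon\,\M c'(\theta)\ge\max_i\M c(\theta+\theta_i).
$$
For each $\theta$, the right side exceeds $\lambda$ with probability $1-(1-|\Theta|)^J\ge\frac12$. Therefore $\lambda/2\le A_k(N)J^{1/2}$, which gives $|\Theta|\le8A_k(N)^2\lambda^{-2}$. Since $\M c\le N^{1/2}$, the lemma follows by integrating in $\lambda$.
\end{proof}

\section{A matrix pencil with a root of high multiplicity}\label{S:pencil}

The determinant in the next proposition has degree $2m$ in $t$. The point is that, near $t=s$, it grows at a rate that does not depend on $m$.

\begin{proposition}\label{P:pencil}
Let $k\ge3$ and $m\ge4k-4$. There exist real symmetric $m\times m$ matrices $S_0,\dots,S_3$, with $S_0$ a permutation matrix and $S_3\ne0$, such that
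$$
S(t,s):=t^2S_0+tS_1+sS_2+s^kS_3
$$
satisfies
\begin{equation}\label{E:det}
|\det S(t,s)|\lesssim(1+|s|)^\nu\qquad\text{for all real $t,s$ with }|t-s|\le1.
\end{equation}
Here $\nu$ is bounded in terms of $k$ alone. If $k=3$ and $8$ divides $m$, we may take $\nu=12$.
\end{proposition}

We use the classical fact that every plane curve, including singular and reducible ones, has a linear determinantal equation.

\begin{theorem}[\cite{Dickson}; see also \cite{Beauville}]\label{T:dickson}
Every homogeneous polynomial $F\in\C[X,Y,Z]$ of degree $\mu\ge1$ is the determinant of a $\mu\times\mu$ matrix whose entries are linear forms in $X,Y,Z$.
\end{theorem}

If $F(1,0,0)=1$, the matrix multiplying $X$ has determinant $1$. Multiplying by its inverse, we obtain complex matrices $U,V$ with
\begin{equation}\label{E:UV}
F(X,Y,Z)=\det(XI-YU-ZV).
\end{equation}

\begin{lemma}\label{L:curve}
Let $D\ge2$ and $\mu\ge1$ be integers. There exist complex $\mu\times\mu$ matrices $U,V$, an integer $K\ge0$, and a homogeneous polynomial $P_0$ of degree at most $\frac12(D-1)(D-2)$ such that
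$$
\det\big(t^DI-s^{D-1}(tU+sV)\big)=(t-s)^KP_0(t,s).
$$
\end{lemma}

\begin{proof}
Consider the set of exponents
$$
\Gamma:=\{Di+l:\ i,l\in\Z_{\ge0},\ i+l\le\mu\}\subseteq\{0,1,\dots,D\mu\},
$$
and put $K:=\#\Gamma-1$. An integer in $[0,D\mu]\setminus\Gamma$ has the form $Di+l$ with $0\le i<\mu$ and $\mu-i<l\le D-1$. The number of such integers, which is $D\mu-K$, is therefore at most
$$
\sum_{u\ge1}(D-1-u)_+=\tfrac12(D-1)(D-2).
$$

A polynomial $P(t)=\sum_{\gamma\in\Gamma}p_\gamma t^\gamma$ is divisible by $(t-1)^K$ if and only if
$$
\sum_{\gamma\in\Gamma}p_\gamma\gamma^u=0\qquad\text{for }0\le u<K.
$$
These $K$ equations in $K+1$ unknowns have a nonzero solution. Any $K$ columns of the system form an invertible Vandermonde matrix, so no $p_\gamma$ vanishes, and we may normalize $p_{D\mu}=1$.

For each $\gamma\in\Gamma$ choose one representation $\gamma=Di+l$ with $i+l\le\mu$, and set
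$$
F(X,Y,Z):=\sum_{\gamma\in\Gamma}p_\gamma X^iY^lZ^{\mu-i-l}.
$$
The exponent $D\mu$ arises only from $(i,l)=(\mu,0)$, so $F(1,0,0)=1$. With $U,V$ as in \eqref{E:UV}, the determinant in the lemma equals
$$
F(t^D,ts^{D-1},s^D)=s^{D\mu}P(t/s).
$$
This is $(t-s)^K$ times a homogeneous polynomial of degree $D\mu-K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pencil}]
Apply Lemma~\ref{L:curve} with $D:=2k-2$ and $\mu:=\lfloor m/(4k-4)\rfloor$. Thus $\deg P_0\le(2k-3)(k-2)$. Define $k-1$ commuting $\mu\times\mu$ matrices by
$$
B_1:=s^kI,\qquad B_2:=tU+sV,\qquad B_i:=sI\quad(3\le i\le k-1).
$$
Let $H(t,s)$ be the $(k-1)\times(k-1)$ block matrix with $t^2I$ in each diagonal position, $-B_i$ in position $(i,i+1)$, indices being read modulo $k-1$, and zeros elsewhere. For example, when $k=3$,
$$
H(t,s)=\begin{pmatrix}t^2I&-s^3I\\-(tU+sV)&t^2I\end{pmatrix}.
$$
Since $B_1\cdots B_{k-1}=s^{D-1}(tU+sV)$, we have
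$$
\det H(t,s)=\det\big(t^DI-B_1\cdots B_{k-1}\big)=(t-s)^KP_0(t,s).
$$

It remains to make $H$ real and symmetric. Let $m_0:=m-(4k-4)\mu<4k-4$, and for real $t,s$ put
$$
H_\R:=\begin{pmatrix}\operatorname{Re}H&-\operatorname{Im}H\\\operatorname{Im}H&\operatorname{Re}H\end{pmatrix},\qquad
S:=\begin{pmatrix}0&H_\R&0\\H_\R^T&0&0\\0&0&t^2I_{m_0}\end{pmatrix}.
$$
Then $S$ has the required form, $S_0$ is a permutation matrix, and $S_3\ne0$ because of the block $B_1$. Finally, $|\det S|=|t|^{2m_0}|\det H|^4$, so \eqref{E:det} holds with
$$
\nu:=4(2k-3)(k-2)+2m_0.
$$
If $k=3$ and $8$ divides $m$, then $m_0=0$ and $\nu=12$.
\end{proof}

\section{Focusing at integer times}\label{S:focus}

We now bound an extension operator from below by the Weyl maximal operator. The result of this section is unconditional.

\begin{proposition}\label{P:focus}
Let $k$, $m$ and $\nu$ be as in Proposition~\ref{P:pencil}. There is a constant $C=C(k,m)$ with the following property. For every sufficiently large integer $N$, there exist a real function $\phi_N\in C_c^\infty((-2,2)^m)$, a number $1\le L_N\le N^C$, and a measurable function $f_N$ supported in $Q\times L_NQ$, with $|f_N|\le1$, such that
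\begin{equation}\label{E:phiN}
\|\phi_N\|_{C^r}\lesssim N^{Cr},\qquad r\ge1,
\end{equation}
and
\begin{equation}\label{E:lower}
\|\E_{\phi_N}f_N\|_q\gtrsim L_N^{\frac mq}\,N^{-(\nu+1)(\frac12-\frac1q)}A_k(N),\qquad2<q<\infty.
\end{equation}
\end{proposition}

We will prove \eqref{E:lower} by duality, using test functions with quadratic phase.

\begin{lemma}\label{L:chirp}
Let $B$ be a real symmetric $m\times m$ matrix with eigenvalues $\lambda_1,\dots,\lambda_m$, let $z\in\R^m$, and let $\psi(\xi):=\chi(\xi)e(B[\xi]+z\cdot\xi)$. For $2<q<\infty$,
$$
\|\check\psi\|_{q'}\lesssim\prod_{i=1}^m(1+|\lambda_i|)^{\frac12-\frac1q},
$$
uniformly in $B$ and $z$.
\end{lemma}

\begin{proof}
The linear term only translates $\check\psi$, so we may take $z=0$. After a rotation, which preserves the bounds on $\chi$ and its derivatives up to constants, we may also take $B$ to be diagonal. Write $\Lambda_i:=1+|\lambda_i|$. For every $I\subseteq\{1,\dots,m\}$, the function $\big(\prod_{i\in I}\Lambda_i^{-1}\partial_i\big)\psi$ is $O(1)$ and is supported in a fixed ball. By Plancherel's theorem, $\|\omega\check\psi\|_2\lesssim1$, where $\omega(x):=\prod_i(1+|x_i|/\Lambda_i)$. Define $u>2$ by $\frac1u=\frac12-\frac1q$. H\"older's inequality gives
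$$
\|\check\psi\|_{q'}\le\|\omega\check\psi\|_2\,\|\omega^{-1}\|_u\lesssim\prod_i\Lambda_i^{1/u}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:focus}]
Write $A:=A_k(N)$, and fix $c\in\C^N$ with $\|c\|_2=1$ and $\int_0^1\M c=A$. Set
$$
R:=N^{km},\qquad L=L_N:=6RN.
$$

\emph{Step 1: The hypersurface.} For $\xi\in Q$ and $v\in\R$, let
$$
G(\xi,v):=\sum_{a=1}^Nc_a\,e\big(av-aRS_2[\xi]-a^kRS_3[\xi]\big).
$$
By periodicity in $v$,
\begin{equation}\label{E:Gmax}
\max_{0\le v\le1}|G(\xi,v)|=\M c(-RS_3[\xi])\ge1.
\end{equation}
Because $S_3\ne0$, the function $S_3[\xi]$ has nonzero gradient at some interior point of $Q$. The image of Lebesgue measure on $Q$ under this function therefore dominates a positive multiple of Lebesgue measure on a fixed interval. Since $\M c$ is $1$-periodic and $R$ is large,
\begin{equation}\label{E:push}
\int_Q\M c(-RS_3[\xi])\,d\xi\gtrsim A.
\end{equation}

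Partition $Q$ into cubes $\Delta$ of side $\sigma:=(RN^{k+1})^{-1}$. For each $\Delta$, let $v_\Delta\in[0,1]$ attain the maximum in \eqref{E:Gmax} at the center of $\Delta$. We have $|\nabla_\xi G|\lesssim RN^{k+1/2}$, so $G(\cdot,v)$ varies by $O(N^{-1/2})$ on $\Delta$, uniformly in $v$. Hence, for large $N$,
\begin{equation}\label{E:Glow}
|G(\xi,v_\Delta)|\ge\tfrac12\M c(-RS_3[\xi'])\qquad\text{for all }\xi,\xi'\in\Delta.
\end{equation}

Let $\frac12\Delta$ be the concentric cube with half the side length, and let $\Omega:=\bigcup_\Delta\frac12\Delta$. Adding rescaled bump functions, one in each cube, we obtain a smooth function $v:\R^m\to[0,1]$ which is supported in $Q$, equals $v_\Delta$ on $\frac12\Delta$, and obeys $\|v\|_{C^r}\lesssim\sigma^{-r}$. By \eqref{E:push} and \eqref{E:Glow},
\begin{equation}\label{E:Gint}
\int_\Omega|G(\xi,v(\xi))|\,d\xi\gtrsim A.
\end{equation}
We define
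$$
\phi_N(\xi):=v(\xi)+\chi(\xi)RS_1[\xi],
$$
which satisfies \eqref{E:phiN}.

\emph{Step 2: The function.} Let $g$ vanish outside $\Omega$, and on $\Omega$ let it be the unimodular function for which $g(\xi)G(\xi,v(\xi))>0$. Put
$$
f_N(\xi,\eta):=g(\xi)w(\eta),\qquad w(\eta):=\chi\Big(\frac{2\eta}{L}\Big)\,e\Big(-\frac{S_0[\eta]}{4R}\Big).
$$
Then $|f_N|\le1$, $f_N$ is supported in $Q\times LQ$, and
\begin{equation}\label{E:slice}
\E_{\phi_N}f_N(t,x,y)=\int g(\xi)\,\check w(y+t\xi)\,e\big(t\phi_N(\xi)+x\cdot\xi\big)\,d\xi.
\end{equation}
As $S_0$ is a symmetric permutation matrix, $S_0^2=I$, and so
$$
z\cdot\eta-\frac{S_0[\eta]}{4R}=RS_0[z]-\frac{S_0[\eta-2RS_0z]}{4R}.
$$
If $z\in\frac32NQ$, the critical point $2RS_0z$ lies in $\frac12LQ$, where the cutoff in $w$ equals $1$. After the substitution $\eta=L\zeta/2$, the phase is a fixed nondegenerate quadratic form, centered at a point of $Q$, multiplied by the large parameter $L^2/(16R)\ge N^2$. Stationary phase gives
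\begin{equation}\label{E:w}
\check w(z)=c_*R^{\frac m2}e(RS_0[z])\big(1+O(N^{-2})\big),\qquad z\in\tfrac32NQ,
\end{equation}
where $c_*\ne0$ depends only on $S_0$.

\emph{Step 3: Testing near an integer time.} Fix $a\in\{1,\dots,N\}$, $h\in[0,\frac16]$ and $y\in\frac13NQ$, and let $t:=a+h$. Then $y+t\xi\in\frac32NQ$ for all $\xi\in Q$. We test \eqref{E:slice} against $\check\psi$, where
$$
\psi(\xi):=\chi(\xi)\,e\big(RS(t,a)[\xi]+2Rt\,S_0y\cdot\xi\big).
$$
For $\xi\in Q$, the phases combine as follows:
\begin{multline*}
RS_0[y+t\xi]+t\phi_N(\xi)-RS(t,a)[\xi]-2Rt\,S_0y\cdot\xi\\
=RS_0[y]+tv(\xi)-aRS_2[\xi]-a^kRS_3[\xi].
\end{multline*}
By Parseval's identity and \eqref{E:w}, we deduce that
\begin{equation}\label{E:pair}
\int\E_{\phi_N}f_N(t,x,y)\,\overline{\check\psi(x)}\,dx=c_*R^{\frac m2}e(RS_0[y])\big(b_a(h)+O(N^{-2})\big),
\end{equation}
where
$$
b_a(h):=\int g(\xi)\,e\big((a+h)v(\xi)-aRS_2[\xi]-a^kRS_3[\xi]\big)\,d\xi.
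$$

The eigenvalues $\lambda_i$ of $S(t,a)$ are $O(N^k)$. By \eqref{E:det} and our choice of $R$,
$$
\prod_{i=1}^m(1+R|\lambda_i|)=R^m|\det S(t,a)|+O\big((RN^k)^{m-1}\big)\lesssim R^mN^\nu.
$$
Lemma~\ref{L:chirp} thus gives $\|\check\psi\|_{q'}\lesssim(R^mN^\nu)^{1/2-1/q}$. Applying H\"older's inequality in \eqref{E:pair}, we conclude that
\begin{equation}\label{E:fixed}
\|\E_{\phi_N}f_N(a+h,\cdot,y)\|_{L^q(\R^m)}\gtrsim R^{\frac mq}N^{-\nu(\frac12-\frac1q)}\big(|b_a(h)|-O(N^{-2})\big)_+.
\end{equation}

\emph{Step 4: Summing over the times.} Since $0\le hv\le\frac16$, we have $\cos(2\pi hv)\ge\frac12$. By the Cauchy--Schwarz inequality, the choice of $g$, and \eqref{E:Gint},
$$
\Big(\sum_{a=1}^N|b_a(h)|^2\Big)^{\frac12}\ge\operatorname{Re}\sum_{a=1}^Nc_ab_a(h)=\int_\Omega|G(\xi,v(\xi))|\cos(2\pi hv(\xi))\,d\xi\gtrsim A.
$$
The errors in \eqref{E:fixed} have $\ell^2$ norm $O(N^{-3/2})$, which is negligible because $A\ge1$. Passing from $\ell^2$ to $\ell^q$ loses at most a factor $N^{1/2-1/q}$, so
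$$
\Big(\sum_{a=1}^N\|\E_{\phi_N}f_N(a+h,\cdot,y)\|_{L^q(\R^m)}^q\Big)^{\frac1q}\gtrsim R^{\frac mq}N^{-(\nu+1)(\frac12-\frac1q)}A.
$$
Raising this to the power $q$ and integrating over $h\in[0,\frac16]$ and $y\in\frac13NQ$, we obtain \eqref{E:lower}, since $L=6RN$.
\end{proof}

\begin{remark}
A model example shows why arithmetic should intervene. Let $\mathbb F$ be a finite field of characteristic $3$, and let $\mathbf e(u):=e(\operatorname{Tr}(u)/3)$. Cubing is then additive, and $\mathbf e(u^3)=\mathbf e(u)$. Take $m=2$ and $\phi(\xi):=\xi_1^2+\xi_2^{2/3}$, and define $\E_\phi$ with $\mathbf e$ in place of $e$ and an average over $\mathbb F^4$ in place of the integral. For $f(\xi,\eta):=\mathbf e(-\eta_1\eta_2/2)$, the average in $\eta$ leaves a Gauss sum with quadratic part
$$
t\xi_1^2+2t^2\xi_1\xi_2+t^3\xi_2^2=t(\xi_1+t\xi_2)^2.
$$
This form has rank one for every $t\ne0$, so $|\E_\phi f|=|\mathbb F|^{-3/2}$ at $|\mathbb F|^3(|\mathbb F|-1)$ points. A uniform $L^\infty\to\ell^q$ estimate therefore requires $q\ge\frac83$, whereas $\frac{2n}{n-1}=\frac52$. In this model the restriction estimate fails because cubic phases are linear. Over the reals, $W_3(N)$ measures how well cubic phases can be imitated by linear ones.
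\end{remark}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

If $m<4k-4$, then \eqref{E:main} follows from the trivial bound $W_k(N)\le N^{1/2}$ once $C_k\ge4k$. We may therefore assume that $m\ge4k-4$. By Lemma~\ref{L:L1} and the monotonicity of $W_k$, it suffices to prove that
\begin{equation}\label{E:goal}
A_k(N)\lesssim_\eps N^{\frac{\nu+1}{2n}+\eps}
\end{equation}
for $N=2^j$ with $j$ large. Indeed, $\nu$ is bounded in terms of $k$, and $\nu=12$ when $k=3$ and $n\equiv1\pmod{16}$.

Define $\phi$ by \eqref{E:glue}, with $\psi_j:=\phi_{2^j}$ taken from Proposition~\ref{P:focus}. For $N=2^j$, the function $T_jf_N$ is bounded by $1$ and supported in $Q\times\ell_jQ$, where
$$
\ell_j:=\delta_jL_N/\rho_j.
$$
In both parts below we choose $\delta_j$ so that $\ell_j\le\frac12$. By \eqref{E:norms} and \eqref{E:lower},
\begin{equation}\label{E:test}
\|\E_\phi T_jf_N\|_q\gtrsim\delta_j^{m-\frac{m+1}q}L_N^{\frac mq}\,N^{-(\nu+1)(\frac12-\frac1q)}A_k(N).
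\end{equation}
We will let $q$ decrease to $\frac{2n}{n-1}=\frac nm$, so that $\frac12-\frac1q\to\frac1{2n}$.

\begin{proof}[Proof of part (a)]
Choose the $\delta_j$ to decrease so rapidly that $\phi\in C^\infty$. On the scaling line we have $m-\frac{m+1}q=\frac mp$, and \eqref{E:norms} gives $\|T_jf_N\|_p\lesssim(\delta_jL_N)^{m/p}$. Comparing with \eqref{E:test}, we see that $\RR^*_\phi(p\to q)$ implies
$$
A_k(N)\lesssim L_N^{m(\frac1p-\frac1q)}N^{(\nu+1)(\frac12-\frac1q)},
$$
an inequality in which $\delta_j$ no longer appears. As $q\searrow\frac nm$ along the scaling line, $p\to\frac nm$ as well. Since $1\le L_N\le N^C$, this proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of part (b)]
Take $\delta_j:=2^{-C'j}$, with $C'=C'(k,m,r)$ large. By \eqref{E:phiN}, condition \eqref{E:Cr} holds, so $\phi\in C^r$.

To make use of an $L^\infty$ hypothesis, we fill out the rulings with translates. For $\beta\in2\ell_j\Z^m\cap\frac12Q$, let $F_\beta(\xi,\eta):=T_jf_N(\xi,\eta-\beta)$. There are $\gtrsim\ell_j^{-m}$ of these functions. They have essentially disjoint supports in $Q\times Q$, and
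$$
|\E_\phi F_\beta(t,x,y)|=|\E_\phi T_jf_N(t,x+t\beta,y)|.
$$
For independent random signs $\epsilon_\beta$, complex numbers $z_\beta$, and $q\ge2$, we have
$$
\mathbb E\Big|\sum_\beta\epsilon_\beta z_\beta\Big|^q\ge\Big(\sum_\beta|z_\beta|^2\Big)^{q/2}\ge\sum_\beta|z_\beta|^q.
$$
Applying $\RR^*_\phi(\infty\to q)$ to $\sum_\beta\epsilon_\beta F_\beta$ and averaging, we therefore find that $\|\E_\phi T_jf_N\|_q\lesssim\ell_j^{m/q}$. Together with \eqref{E:test}, this yields
$$
A_k(N)\lesssim\rho_j^{-\frac mq}\,\delta_j^{\frac nq-m}\,N^{(\nu+1)(\frac12-\frac1q)}.
$$
Here $\rho_j^{-1}\lesssim(\log N)^2$ and $\delta_j=N^{-C'}$. Taking $q$ sufficiently close to $\frac nm$ proves \eqref{E:goal}.
\end{proof}

\section{Consequences for Weyl sums: Proof of Corollary~\ref{C:weyl}}\label{S:cor}

\begin{proof}[Proof of (1)]
Surface measure on $\Sigma_\phi$ is comparable to $d\xi\,d\eta$, so Theorem~\ref{T:main} applies with $n$ arbitrarily large. Hence $W_k(N)\lesssim_\eps N^\eps$ for all $\eps>0$. By Chebyshev's inequality, the set of $\theta\in[0,1]$ at which the supremum in (1) exceeds $N^{1/2+2\eps}$ has measure $O(N^{-2\eps})$. The Borel--Cantelli lemma now gives the almost everywhere bound for dyadic $N$. A shorter sum is obtained from a dyadic one by convolving in $x$ with a Dirichlet kernel, whose $L^1$ norm is $O(\log N)$. The bound therefore holds for all $N$.
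\end{proof}

\begin{proof}[Proof of (2)]
Write $\boldsymbol\theta:=(\theta_{j+1},\dots,\theta_k)$, and let $\mathcal N(\boldsymbol\theta)$ be the supremum in (2). Put $B:=N^{j+1}$ and
$$
s(a):=\sum_{i=1}^j(Ba)^i,\qquad1\le a\le N.
$$
These are distinct positive integers of size $N^{O(1)}$. Given $x_1,\dots,x_j\in[0,1)$, the number
$$
x:=\sum_{i=1}^j\lfloor Bx_i\rfloor B^{-i-1}
$$
satisfies $B^ix\equiv x_i+O(B^{-1})\pmod1$ for $1\le i\le j$. Hence
$$
xs(a)\equiv x_1a+\dots+x_ja^j+O(N^{-1})\pmod1,\qquad1\le a\le N.
$$

Since $3j\le k$, we may write $s(a)^3=\sum_{i=1}^k\kappa_ia^i$. Let $\boldsymbol\kappa:=(\kappa_{j+1},\dots,\kappa_k)$ and $c_a':=c_a\,e(\sum_{i>j}\theta_ia^i)$. The preceding congruence shows that, for every real $\vartheta$,
$$
\mathcal N(\boldsymbol\theta+\vartheta\boldsymbol\kappa)\le\sup_x\Big|\sum_{a\le N}c_a'\,e\big(xs(a)+\vartheta s(a)^3\big)\Big|+O(1).
$$
By the bound for $W_3$, the $L^2([0,1];d\vartheta)$ norm of the right side is $O(N^{1/2+\eps})$, uniformly in $\boldsymbol\theta$. Squaring, integrating in $\boldsymbol\theta$, and using translation invariance, we obtain $\|\mathcal N\|_{L^2(\T^{k-j})}=O(N^{1/2+\eps})$. We conclude as in (1).
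\end{proof}

\begin{proof}[Proof of (3)]
For dyadic $N$, let $u_N$ be the part of the solution with frequencies $N/2<|a|\le N$. Apply the bound for $W_3$ to the positive frequencies and, after conjugation, to the negative ones. Integrating over one period in time, we get
$$
\int\sum_NN^{2s'}\|u_N(t)\|_{L^\infty(\T)}^2\,dt\lesssim\sum_NN^{2s}\|u_N(0)\|_{L^2(\T)}^2<\infty.
$$
Thus $\sup_NN^{s'}\|u_N(t)\|_\infty<\infty$ for almost every $t$. Since $0<s'<1$, Bernstein's inequality shows that $u(t)\in C^{s'}(\T)$ at every such time.
\end{proof}

\end{document}
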